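\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\allowdisplaybreaks

\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Rupture for strongly degenerate thin-film equations]{Finite-time rupture
for strongly degenerate thin-film equations in three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Smooth, strictly positive solutions to the thin-film equation on the
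three-dimensional torus that reach zero in finite time are constructed for all
sufficiently large mobility exponents. Hence, the one-dimensional positivity theorem
of Bernis and Friedman has no counterpart in dimensions three and higher.
The initial data may be arbitrarily close to a constant in energy and entropy, and
the H\"older exponent at the rupture time is exponentially small in the mobility
exponent. The result persists in the presence of singular potentials, even
repulsive ones. The singularity is a self-similar shrinking hole. Its profile is
found by balancing two exponentially small effects, whose rates are compared through
an integral identity for a planar front. The proof uses no numerical computations.
\end{abstract}

\maketitle

\section{Introduction}

Whether a fourth-order parabolic equation keeps its solutions positive is a basic
question for its analysis and for its discretization. In this paper, we give a
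negative answer, in dimensions $d\ge3$, for strongly degenerate equations of the form
\begin{equation}\label{1.eq}
  \pa_t u = -\diver\big(m(u)\na(\Delta u-f(u))\big)\quad\mbox{in }\T^d=\R^d/\Z^d,
  \qquad u(0)=u^0.
\end{equation}
Our solutions take values in $[0,1)$. The mobility $m$ and the function
$f\in C^\infty((0,1))$ are assumed to satisfy
\begin{equation}\label{1.ass}
\begin{aligned}
  & m(u)=u^nm_0(u),\quad m_0\in C^\infty([0,1)),\quad m_0>0,\quad m_0(0)=1,\\
  & |f^{(j)}(u)|\le C_ju^{-n-j}\quad\mbox{for }j\ge1,\ 0<u\le\tfrac12.
\end{aligned}
\end{equation}

The main example (with $m_0=1$, $f=0$) is the thin-film equation
\begin{equation}\label{1.tfe}
  \pa_t u = -\diver(u^n\na\Delta u),
\end{equation}
which for $d\le2$ governs the height of a viscous film moved by surface tension.
Attractive or repulsive disjoining pressures can be included in $f$. A second example
is the Cahn--Hilliard equation for a binary mixture with the degenerate mobility
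$m(u)=u^n(1-u)^n$ and a polynomial or logarithmic potential \cite{ElGa96}, for which
$d=3$ is the physical dimension.

There is no maximum principle for \eqref{1.tfe}. Its substitute is the decay of the
energy and of the entropies,
\begin{equation}\label{1.ent}
  \frac12\int_{\T^d}|\na u|^2dx \quad\mbox{and}\quad
  \int_{\T^d}\frac{u^\alpha}{\alpha(\alpha-1)}dx,\qquad
  \frac32<\alpha+n<3,\quad \alpha\neq0,1.
\end{equation}
The larger $n$ is, the more heavily the entropies penalize small values of $u$.
Positivity-preserving numerical schemes are built on discrete versions of such
estimates \cite{GrRu00,ZhBe00}. In particular, Braukhoff and J\"ungel \cite{BrJu20}
derived entropy-dissipating finite-difference schemes with global positive solutions,
including one for \eqref{1.tfe} with $n=2$ in any dimension. Their lower bounds depend
on the grid size. This leads to the question whether the differential equation itself
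admits a positive lower bound. Earlier answers go in two directions.

The first direction is positivity for large $n$. Bernis and Friedman \cite{BeFr90}
proved for $d=1$ and $n\ge4$ that positive data give global positive smooth solutions.
The range was enlarged to $n\ge7/2$ in \cite{BBD95,BBDK94,BePu96}. For $d=2,3$,
nonnegative weak solutions were constructed and studied in \cite{BDGG98,DGG98,ElGa96}.
By Dal Passo, Garcke, and Gr\"un \cite{DGG98}, the entropy estimates yield strict
positivity at \emph{almost every} time if $n>3$, $d=2$ or $n>6$, $d=3$. To our
knowledge, it has remained open in every dimension $d\ge2$ whether a sufficiently
large $n$ excludes the exceptional times. Even H\"older continuity has been
established only recently, for $d=2$ and $1/2<n<3$; see \cite{GGU26}, which extends
a theorem of Cornalba, Fischer, and Maringov\'a-Kokavcov\'a.

The second direction is rupture for small $n$ and $d=1$. It was proved in \cite{BBD95}
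for $n<1/2$ under boundary forcing, and by Hilder and Jansen \cite{HiJa26} for
$0<n<1$ on the torus. Simulations and formal asymptotics predict rupture for $n<2$;
see \cite{BBDK94,DDFBM26} and the references in \cite{HiJa26}.

We show that for $d=3$ a large exponent gives rise to a different kind of rupture.
The idea is to look for a self-similar solution
\begin{equation}\label{1.ss}
  u(x,t)=\ell^\mu F(|x|/\ell),\qquad \ell=(\nu(T-t))^{1/\nu},\quad \nu=4-n\mu,
\end{equation}
that describes a closing hole with a flat bottom. Rupture means that $\mu>0$.
The mechanism can be explained formally as follows. Let $w=n\log F$ be the logarithm
of the mobility, and let the hole have the radius $r_1=\lambda^{3/4}$ in the variable
$r=|x|/\ell$, where $1\ll\lambda\ll n$. Near $r_1$, the function $w$ is a rescaled
solution to the front equation
\begin{equation}\label{1.front}
  V'''=-Ve^{-V},
\end{equation}
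with $V(-\infty)=0$ and some limiting slope $V'(+\infty)=\vartheta$. The front is
preceded by capillary ripples, which decay towards the center. They move the bottom of
the hole up or down, depending on their phase, at a rate of about $e^{-3\lambda/8}$.
Outside the hole, $w$ is close to the harmonic function $\vartheta\lambda(1-r_1/r)$
up to the distance $R\approx e^{\vartheta\lambda/4}$, and the surrounding level sinks
at a rate of about $1/R$. In a self-similar solution both rates must agree. They can
be matched by adjusting the phase, provided that $\vartheta>3/2$. An integral identity
for \eqref{1.front} gives
$$
  \vartheta^3\ge4>\frac{27}{8},
$$
which is the inequality that we need.

Closing holes with anomalous exponents are known from the porous-medium equation
\cite{ArGr93}. For thin films they were investigated formally and numerically in
\cite{AEG15,ZFSDTKS18}, where the hole is either dry or covered by a prescribed
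precursor film. Fronts with ripples on a precursor film are classical too
\cite{TuSc90}. In our solution, the precursor is part of the self-similar profile and
its thickness tends to zero. To pass from \eqref{1.ss} to periodic solutions, we adjust
finitely many unstable modes, a well-known device in the study of blow-up;
see, e.g., \cite{MRRS22}.

The method has limits. It gives no numerical value for the threshold $n_0$ below,
it does not show that the rupture is stable, and it does not decide the case $d=2$.

The main results are the following:
\begin{itemize}
\item Rupture: There exists $n_0$ such that for every $n\ge n_0$, every $d\ge3$, and
all $m$, $f$ satisfying \eqref{1.ass}, equation \eqref{1.eq} has a smooth, strictly
positive solution whose minimum reaches zero at a finite time $T$. For $d=3$, this
happens at a single point; see Theorem \ref{thm.main}.
\item Small data: For $d=3$, the initial datum can be chosen constant outside an
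arbitrarily small ball, and the quantities \eqref{1.ent} can be arbitrarily close to
those of this constant.
\item Loss of regularity: At the rupture time, $u(x,T)\sim c_\infty|x|^\mu$ with
$0<\mu\le e^{-c_0n}$, where $c_0>0$ is an absolute constant. Thus, no H\"older
estimate with an exponent above $e^{-c_0n}$ can hold.
\item Self-similar solutions: For $n\ge n_0$, equation \eqref{1.tfe} in $\R^3$ has
solutions \eqref{1.ss} with a smooth positive profile $F$ and $\mu>0$. The number of
possible exponents $\mu$ tends to infinity with $n$; see Theorem \ref{thm.prof}.
\end{itemize}

Section \ref{sec.front} is devoted to the front equation. The profiles are
constructed in Section \ref{sec.prof} and the periodic solutions in
Section \ref{sec.torus}.


\section{Planar front equation}\label{sec.front}

We need a family of solutions to \eqref{1.front} that reach a high level with a slope
larger than $3/2$ and with a second derivative of either sign.
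The vector $\mathbf V=(V,V',V'')$ solves
\begin{equation}\label{2.sys}
  \mathbf V'=A\mathbf V+(1-e^{-V})Ve_3,\qquad A(y_1,y_2,y_3):=(y_2,y_3,-y_1),
\end{equation}
where $e_1,e_2,e_3$ are the unit vectors. The orthogonal matrix $A$ has the eigenvalues
$-1$, $\omega=e^{i\pi/3}$, and $\bar\omega$, and $\mathbf b=(1,\omega,\omega^2)$ is an
eigenvector for $\omega$. We set $\Theta=4\pi/\sqrt3$ and $q=e^{\Theta/2}$.

\begin{lemma}\label{lem.V}
For every $a>0$, there is exactly one solution $V_a$ to \eqref{1.front} on $\R$ with
\begin{equation}\label{2.asy}
  \mathbf V_a(x)=a\im(e^{\omega x}\mathbf b)+O(e^x)\quad\mbox{as }x\to-\infty.
\end{equation}
It depends continuously on $a$, and $V_{qa}(x)=V_a(x+\Theta)$. There are absolute
constants $C,\delta_0>0$ such that the remainder in \eqref{2.asy} is at most
$Ca^2e^x$ if $ae^{x/2}\le\delta_0$.
\end{lemma}

\begin{proof}
No nontrivial solution to $y'=Ay$ is $O(e^x)$ at $-\infty$. Hence, \eqref{2.sys} and
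\eqref{2.asy} amount to
$$
  \mathbf V(x)=a\im(e^{\omega x}\mathbf b)
  +\int_{-\infty}^x e^{(x-s)A}e_3(1-e^{-V(s)})V(s)ds,\qquad \mathbf V=O(e^{x/2}).
$$
Since $|e^{xA}|\le e^{x/2}$ for $x\ge0$, the contraction principle applies on
$\{ae^{x/2}\le\delta_0\}$ in the set $|\mathbf V|\le2ae^{x/2}$. It gives existence,
uniqueness, continuity, and the bound for the remainder. As $V'''\ge-1/e$, the
function $V$ is bounded below on bounded intervals to the right. Then $V'''$ is bounded
there, so the solution is global. The shift relation follows from uniqueness.
\end{proof}

Our main tools are the identities
\begin{align}
  H&:=\tfrac12(V')^2-VV''=\int_{-\infty}^xV^2e^{-V}ds, \label{2.H}\\
  K&:=V'V''+1-(1+V)e^{-V}=\int_{-\infty}^x(V'')^2ds \label{2.K}
\end{align}
for $V=V_a$, which are checked by differentiation. They express the dissipation of
energy and entropy. Since $H>0$, all zeros of $V_a$ are simple. We call a zero
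\emph{upward} if $V_a'>0$ there.

\begin{lemma}\label{lem.K}
There exist $a_+>0$ and a continuous function $x_0:(0,a_+]\to\R$ such that $x_0(a)$
is an upward zero of $V_a$, $x_0(a)\to0$ as $a\to0$, and $K(x_0(a))>1$ for $a=a_+$.
\end{lemma}

\begin{proof}
We claim that every upward zero $x_0$ of $V=V_a$ with $K(x_0)\le1$ satisfies
\begin{equation}\label{2.claim}
  x_0\le C-2\log a
\end{equation}
with an absolute constant $C$. At critical points to the left of $x_0$, we have
$(1+V)e^{-V}=1-K>0$. Thus, $V>-1$ on $(-\infty,x_0]$. Let $V$ attain its positive
maximum over this half-line at $x_1$. Let $x_2$ be the next zero and $x_3<x_0$ the
first critical point after $x_2$, and set $\vartheta=|V'(x_2)|$. By the
Cauchy--Schwarz inequality and \eqref{2.K},
$$
  \frac49\vartheta^3=\bigg(\int_{x_2}^{x_3}|V'|^{1/2}V''dx\bigg)^2
  \le K(x_3)|V(x_3)|\le1.
$$
On $[x_1,x_2]$, the function $V$ is concave, so $|V'|\le\vartheta$. Then \eqref{2.H}
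yields
$$
  \int_0^{V(x_1)}v^2e^{-v}dv\le\vartheta H(x_2)=\frac{\vartheta^3}{2}\le\frac98
  <2=\int_0^\infty v^2e^{-v}dv.
$$
Therefore, $V$ and $V'''$ are bounded on $(-\infty,x_0]$ by an absolute constant.
By interpolation, the same is true for $\mathbf V$ and hence for $H$.
Define $x_a$ by $ae^{x_a/2}=\delta_0$. Lemma \ref{lem.V} and \eqref{2.H} show that
$H(x_a)\ge c>0$ with $c$ independent of $a$. For solutions starting in the compact set
$\{|\mathbf V|\le C,\ H\ge c\}$, the increase of $H$ over a unit interval has a
positive lower bound. Consequently, $x_0\le x_a+C$, which is \eqref{2.claim}.

As $a\to0$, we have
\begin{equation}\label{2.small}
  V_a(x)/a\to e^{x/2}\sin(\sqrt3x/2)\quad\mbox{in }C^2_{\rm loc}(\R).
\end{equation}
Let $x_0(a)$ be the upward zero near $0$, continued by the implicit function theorem to
a maximal interval $(0,a^*)$. Suppose that $K(x_0(a))\le1$ for all $a<a^*$.

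If $a^*<\infty$, then $x_0(a)$ is bounded above near $a^*$ by \eqref{2.claim}. It is
bounded below too, since $V_a(\Theta/4-j\Theta)>0$ for all $a\le a^*$ if the integer
$j$ is large. An accumulation point is a simple zero of $V_{a^*}$, so the curve can be
continued. Hence $a^*=\infty$. Now, $x_0(qa)+\Theta$ is another continuous curve of
zeros of $V_a$. It lies above $x_0(a)$ for small $a$, and thus for all $a$, because the
zeros are simple. It follows that $x_0(q^j)+j\Theta$, $j\ge0$, is a strictly increasing
sequence of zeros of $V_1$. By \eqref{2.claim}, this sequence is bounded. Its limit
is a multiple zero, a contradiction.
\end{proof}

\begin{proposition}\label{prop.front}
For every sufficiently large $L$, there exist $a_-\in(0,a_+)$ and a continuous
function $X:[a_-,a_+]\to\R$ such that
$$
  V_a(X(a))=L,\qquad 1.58\le V_a'(X(a))\le L/2,\qquad
  \pm V_{a_\pm}''(X(a_\pm))\ge e^{-L/2}.
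$$
\end{proposition}

\begin{proof}
We call $a\in(0,a_+]$ admissible if there is $X=X(a)>x_0(a)$ such that $V=V_a$
satisfies
\begin{equation}\label{2.adm}
  V'>0\ \mbox{on }[x_0(a),X],\qquad V(X)=L,\qquad V''(X)\ge-e^{-L/2}.
\end{equation}
By \eqref{2.small}, small $a$ are not admissible. The function $V''$ decreases on
$[x_0(a),X]$, and $\mathbf V_a(x_0(a))$ is bounded for $a\le a_+$. Therefore, the
maximum $\vartheta$ of $V'$ on this interval satisfies
$$
  \vartheta\le C\sqrt L,\qquad V'(X)^2\ge\vartheta^2-2Le^{-L/2}.
$$
Moreover, by \eqref{2.H},
$$
  \frac{\vartheta^2}{2}\ge H(X)+LV''(X)
  \ge\frac1\vartheta\int_0^Lv^2e^{-v}dv-Le^{-L/2}.
$$
This gives $\vartheta^3\ge4-o(1)$ as $L\to\infty$, uniformly in $a$. Since $1.58^3<4$,
the bounds for $V'(X)$ hold for all admissible $a$ if $L$ is large.

For $a=a_+$, identity \eqref{2.K} shows that $V'V''\ge K(x_0(a_+))-1>0$ to the right
of $x_0(a_+)$ as long as $V\ge0$. So $V$ remains increasing and convex, $a_+$ is
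admissible, and $V''(X)\ge c/\sqrt L\ge e^{-L/2}$.

Since $V'$ is concave on $[x_0(a),X]$, it is bounded below there by
$\min\{V'(x_0(a)),1.58\}$. Hence, $X$ is locally bounded and the admissible set is
closed in $(0,a_+]$. The first two conditions in \eqref{2.adm} persist under small
changes of $a$, with $X$ continuous. Thus, the component of $a_+$ in the admissible set
is an interval $[a_-,a_+]$ with $0<a_-<a_+$, and the last condition in \eqref{2.adm}
is an equality at $a_-$.
\end{proof}


\section{Self-similar profile equation}\label{sec.prof}

Let $d=3$. The function \eqref{1.ss} solves \eqref{1.tfe} if the radial function $F$
satisfies
\begin{equation}\label{3.F}
  \diver(F^n\na\Delta F)=\mu F-rF'\quad\mbox{in }\R^3.
\end{equation}
We introduce $\gamma=n\mu$, $w=n\log F$, $Q=nr^2F'$, $P=n\Delta F$, and $M=-r^2F^nP'$.
Then \eqref{3.F} becomes
\begin{align}
  & M'=rQ-\gamma r^2e^{w/n},\qquad Q'=r^2P,\qquad P'=-r^{-2}e^{-w}M, \label{3.lin}\\
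  & w'=r^{-2}e^{-w/n}Q. \label{3.w}
\end{align}
For $(p,\gamma)\in\R^2$, the \emph{regular solution} is the one with
$w(0)=M(0)=Q(0)=0$ and $P(0)=p$. It is obtained near $r=0$ by applying the contraction
principle to the integrated equations, in the space of even holomorphic functions
$(w,P)$ on a small disk. In particular, it depends analytically on $(p,\gamma,1/n)$,
and $F=e^{w/n}$ is smooth at the origin of $\R^3$.

We use two normalizations. Inside the hole, we set
$$
  \tau=\tfrac34r^{4/3},\qquad y=(r^{-3}M,\ r^{-7/3}Q,\ r^{-2/3}P).
$$
With $D=-\operatorname{diag}(\frac94,\frac74,\frac12)$, system
\eqref{3.lin}--\eqref{3.w} reads as
\begin{equation}\label{3.y}
  \frac{dy}{d\tau}=\Big(A+\frac D\tau\Big)y+(1-e^{-w})y_1e_3
  -\frac{3\gamma}{4\tau}e^{w/n}e_1,\qquad \frac{dw}{d\tau}=e^{-w/n}y_2.
\end{equation}
Outside the hole, we regard $w$ as given. Then \eqref{3.lin} is a homogeneous linear
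system for $(M,Q,P,\gamma)$, with constant $\gamma$, and its solution space has
dimension four. We call a solution \emph{tame} if
\begin{equation}\label{3.Y}
  Y=e^{-w/n}\Big(\frac{kM}{r^2},\ \frac Qr,\ \frac{rP}{k}\Big),
  \qquad\mbox{where } k=(re^{-w})^{1/3},
\end{equation}
is bounded as $r\to\infty$. We begin with constant mobility and set
$g(\tau)=\tau^{-3/2}e^{\tau/2}$.

\begin{lemma}\label{lem.lin}
Consider \eqref{3.lin} with $w=0$.

{\rm (i)} The tame solutions form a plane, parametrized by $(M(0),Q(0))$. They satisfy
$\gamma=c_1Q(0)+c_2M(0)$ with constants $c_1,c_2>0$ and, for $0<r\le1$,
$$
  |M(r)-M(0)|+|Q(r)-Q(0)|+r^3|P(r)|\le Cr^2\big(|M(0)|+|Q(0)|\big).
$$

{\rm (ii)} There is a real-linear isomorphism $z:\R^2\to\mathbb C$ such that the
solution with $M(0)=Q(0)=0$ and $P(0)=p$ satisfies, with $z=z(p,\gamma)$,
$$
  y(\tau)=g(\tau)\big(\im(ze^{i\sqrt3\tau/2}\mathbf b)+o(1)|z|\big)
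  \quad\mbox{as }\tau\to\infty.
$$
\end{lemma}

\begin{proof}
The system is equivalent to
$$
  W'''+rW=\gamma,\qquad P=W/r,\quad Q=\gamma r-W'',\quad M=W-rW'.
$$
Let $\zeta=e^{3\pi i/4}$ and $Z(r)=\int_0^\infty e^{\zeta sr-s^4/4}ds$. Then
$$
  Z'''+rZ=\frac1\zeta\int_0^\infty(\zeta r-s^3)e^{\zeta sr-s^4/4}ds=e^{i\pi/4},
  \qquad Z(0)>0,\qquad iZ''(0)>0.
$$
As $Z$ and its derivatives are bounded for $r\ge0$, both $W=\re Z$ and $W=\im Z$ give
tame solutions with $\gamma=1/\sqrt2$. The first has $M(0)>0=Q(0)$ and the second has
$Q(0)>0=M(0)$.

The eigenvalues of $A+D/\tau$ are $\omega_j-3/(2\tau)+O(\tau^{-2})$, where
$\omega_j^3=-1$. Indeed, all entries of the eigenvectors $(1,\omega_j,\omega_j^2)$ of
$A$ have modulus one, so the first-order correction is $\operatorname{tr}D/(3\tau)$.
By Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CoLe55}, the system
$dy/d\tau=(A+D/\tau)y$ has the fundamental solutions
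\begin{equation}\label{3.lev}
  \tau^{-3/2}e^{\omega_j\tau}\big((1,\omega_j,\omega_j^2)+o(1)\big),\qquad j=1,2,3.
\end{equation}
Since $\re Z$ provides a polynomially bounded solution with $\gamma\neq0$, every solution
satisfies $y/g=\im(ze^{i\sqrt3\tau/2}\mathbf b)+o(1)$ for a unique $z\in\mathbb C$, and
the map from solutions to $z$ is onto. Its kernel has dimension two and contains all
tame solutions. So the kernel and the set of tame solutions both equal the span of the
two solutions above. This proves (i), the estimate being a consequence of $Q'=rW$ and
$M'=-rW''$. It also shows that $z=M(0)=Q(0)=0$ only for the trivial solution, which
gives (ii).
\end{proof}

Next, we show that small regular solutions develop into the fronts of
Section \ref{sec.front}.

\begin{lemma}\label{lem.in}
For $a>0$ and $\tau_0\ge1$, define $(p,\gamma)$ by
\begin{equation}\label{3.par}
  z(p,\gamma)=ae^{-i\sqrt3\tau_0/2}/g(\tau_0).
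\end{equation}
Let $(a,x)$ range over a compact subset of $(0,\infty)\times\R$. If $\tau_0$ and $n$
are large, the regular solution to \eqref{3.lin}--\eqref{3.w} exists up to
$\tau=\tau_0+x$, and $(w,y)(\tau_0+x)\to(V_a,\mathbf V_a)(x)$ uniformly as
$\tau_0,n\to\infty$.
\end{lemma}

\begin{proof}
Let $\delta(\tau)=|z|g(\tau)$ and let $y^{\rm lin}$ be the solution from
Lemma \ref{lem.lin} (ii). For $\tau\ge1$,
$$
  |p|+|\gamma|+|y^{\rm lin}(\tau)|+\max_{[1,\tau]}\delta+\int_1^\tau\delta\,ds
  \le C\delta(\tau).
$$
We claim that, as long as $\delta(\tau)$ is below a small absolute constant,
\begin{equation}\label{3.boot}
  |w|+|y|\le C\delta,\qquad |y-y^{\rm lin}|\le C\delta^2.
\end{equation}
This holds at $\tau=1$ by smooth dependence on $(p,\gamma)$, uniformly in $n\ge1$.
Suppose that $|y-y^{\rm lin}|\le\delta$ and $|w|\le1$ on $[1,\tau]$. The last equation
in \eqref{3.y} gives $|w|\le C\delta$, so the equations for $y$ and $y^{\rm lin}$ differ
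by terms of size $C\delta^2$. By \eqref{3.lev}, the propagator of $A+D/\tau$ from $s$ to
$\tau\ge s$ has norm at most $Cg(\tau)/g(s)$. Duhamel's formula yields
$$
  |y-y^{\rm lin}|(\tau)\le C\delta(\tau)\Big(\delta(1)+\int_1^\tau\delta\,ds\Big)
  \le C\delta(\tau)^2,
$$
and \eqref{3.boot} follows by continuation. Integrating the equation for $w-y_1$, we
also find that $|w-y_1|\le C(|z|+\delta/\tau+\delta^2/n)$.

Take any sequence with $\tau_0,n\to\infty$ along which $a$ converges. Then $z\to0$ and
$\delta(\tau_0+x)\to ae^{x/2}$. A subsequence of $(w,y)(\tau_0+\cdot)$ converges locally
uniformly on a half-line $(-\infty,x_*]$. The limit satisfies $w=y_1$ and solves
\eqref{2.sys}. By \eqref{3.boot} and Lemma \ref{lem.lin} (ii), it satisfies
\eqref{2.asy}, so it equals $(V_a,\mathbf V_a)$. Continuous dependence for \eqref{3.y}
extends existence and convergence to bounded intervals to the right of $x_*$.
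\end{proof}

We turn to the exterior of the hole. For $L,\lambda>2$, we define $\theta=1.55$,
$r_1=\lambda^{3/4}$, and the intervals
$$
  I(r)=\Big[\frac{\theta\lambda r_1}{r^2}-\frac1{\lambda^2r},\
  \frac{L\lambda r_1}{r^2}+\frac1{\lambda^2r}\Big],\qquad r\ge r_1.
$$
Note that $\lambda r_1=r_1^{7/3}$.

\begin{lemma}\label{lem.out}
Let $L$ be sufficiently large, and let $\lambda$ and $n/\lambda$ be sufficiently large
depending on $L$. Let $w\in C^1([r_1,\infty))$ and $\eta_1,\eta_2\in\R$ satisfy
$$
  |w(r_1)-L|\le1,\qquad w'(r)\in I(r)\ \mbox{for }r\ge r_1,\qquad
  |\eta_1|\le2L,\qquad 1.57\le\eta_2\le L-1.
$$
Then \eqref{3.lin} has a unique tame solution with $M(r_1)=r_1^3\eta_1$ and
$Q(r_1)=r_1^{7/3}\eta_2$. The numbers $P(r_1)$ and $\gamma$ depend continuously on
$\lambda$, $\eta_1$, $\eta_2$, and $w(r_1\,\cdot)\in C^1_{\rm loc}([1,\infty))$.
Furthermore,
\begin{align}
  & r_1^{-2/3}|P(r_1)|\le\tfrac12e^{-L/2},\qquad
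  e^{-L\lambda/2}\le\gamma\le e^{-0.38\lambda}, \label{3.out1}\\
  & r^{-2}e^{-w/n}Q\in I(r)\ \mbox{ for }r\ge r_1,\qquad
  r^{-1}e^{-w/n}Q=\gamma+O(1/r)\ \mbox{ as }r\to\infty. \label{3.out2}
\end{align}
\end{lemma}

\begin{proof}
In this proof, $C$ is independent of $L$, while $C_L$ may depend on it. Limits refer to
$\lambda,n/\lambda\to\infty$ with $L$ fixed, and they are uniform in $w$.

{\em Step 1: The outer length scale.} Set $\sigma=1-r_1/r$ and $R=e^{w(\lambda^2)/4}$.
Integrating $w'\in I$ gives
\begin{equation}\label{3.R}
  w\ge L-2+\theta\lambda\sigma\ \mbox{ on }[r_1,\lambda^2],\qquad
  e^{\theta\lambda/4}\le R\le e^{L\lambda/2}.
\end{equation}
For $r\ge\lambda^2$, we have $|rw'|\le2L\lambda^{-1/4}$ and
$|w-4\log R|\le L\lambda^{-1/4}+\lambda^{-2}\log r$. Hence, for every fixed $\rho>0$,
\begin{equation}\label{3.conv}
  R^4e^{-w}\to1\ \mbox{ uniformly on }[\lambda^2,\rho R],\qquad
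  e^{w/n}\to1\ \mbox{ uniformly on }[r_1,\rho R].
\end{equation}
Thus, in the variable $\rho=r/R$, the system for $(R^{-2}M,Q,R^3P,R\gamma)$ converges
locally uniformly on $(0,\infty)$ to the system of Lemma \ref{lem.lin}.

{\em Step 2: The far field.} The vector \eqref{3.Y} solves
$$
  Y'=k(AY-\gamma e_1)+r^{-1}BY,
$$
where $B$ is a diagonal matrix whose entries are affine functions of $rw'$ and $rw'/n$.
For $\rho\ge1$, the function $Rk=(\rho R^4e^{-w})^{1/3}$ is increasing and at least
$1/2$, so $kr\ge\rho/2$. Fix a large absolute constant $\rho_*$ and use
$s=\int_{\rho_*R}^rk\,dr$ as the independent variable. The operator $d/ds-A$ has a
fundamental solution $\Gamma$ with $|\Gamma(s)|\le e^{-|s|/2}$. Since $Ae_2=e_1$, the
tame solutions are the bounded solutions to
$$
  Y(s)=\gamma e_2+be^{-s}(1,-1,1)
  +\int_0^\infty\Gamma(s-s')\frac{BY}{kr}(s')ds',\qquad b,\gamma\in\R.
$$
The integral operator has norm at most $C/\rho_*\le1/2$ in $L^\infty$. The same is true
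with the weight $\rho$, since $0\le d\log\rho/ds\le1/4$. We conclude that the tame
solutions form a plane and that $Y=\gamma e_2+O(1/\rho)$, which is the second statement
in \eqref{3.out2}. By dominated convergence in the Neumann series, the plane is
continuous with respect to locally uniform convergence of the coefficients. In
particular, it depends continuously on $w$, and after the rescaling of Step 1 it
converges to the plane of Lemma \ref{lem.lin} (i).

Set $\rho_0=e^{-L/2}$ and $r_2=\rho_0R$. We apply Lemma \ref{lem.lin} (i) at the small
radius $\rho_0$ and use the convergence of the planes. This shows that every tame
solution satisfies
\begin{align}
  \rho_0R^3|P(r_2)|+R|\gamma| &\le C\big(|Q(r_2)|+R^{-2}|M(r_2)|\big), \label{3.a}\\
  |R\gamma-c_1Q(r_2)| &\le C\big(\rho_0^2|Q(r_2)|+R^{-2}|M(r_2)|\big), \label{3.b}\\
  \sup_{r\ge r_2}R|Y(r)| &\le C_L\big(|Q(r_2)|+R^{-2}|M(r_2)|\big). \label{3.c}
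\end{align}

{\em Step 3: The harmonic region.} For an arbitrary tame solution, let
$$
  N=\max_{[r_1,r_2]}|Q|+\lambda r_1^{-2}|M(r_1)|.
$$
The equation for $M$ gives $|M|\le C(N+|\gamma|r)r^2(\lambda^{-1}+\sigma)$ on
$[r_1,r_2]$. We insert this into \eqref{3.a}. Since $\rho_0$ is small, we obtain
\begin{equation}\label{3.M}
  \rho_0R^3|P(r_2)|+R|\gamma|\le CN,\qquad |M|\le CNr^2(\lambda^{-1}+\sigma)
  \ \mbox{ on }[r_1,r_2].
\end{equation}
We integrate the equation for $P$ from $r_2$ and the equation for $Q$ from $r_1$.
By Fubini's theorem and $r^3-r_1^3\le3r^3\sigma$,
\begin{align*}
  |P(r_1)| &\le \frac{CN}{\rho_0R^3}
  +CN\int_{r_1}^{r_2}(\lambda^{-1}+\sigma)e^{-w}dr, \\
  \max_{[r_1,r_2]}|Q-Q(r_1)| &\le CN\rho_0^2
  +CN\int_{r_1}^{r_2}r^3\sigma(\lambda^{-1}+\sigma)e^{-w}dr.
\end{align*}
We split both integrals into three parts. On $[r_1,2r_1]$, estimate \eqref{3.R} and
$dr\le4r_1d\sigma$ bound them by $Ce^{-L}r_1\lambda^{-2}$ and
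$Ce^{-L}r_1^4\lambda^{-3}=Ce^{-L}$, respectively. On $[2r_1,\lambda^2]$, both are at most
$C\lambda^8e^{-\lambda/2}$. On $[\lambda^2,r_2]$, they are at most $CR^{-3}$ and
$C\rho_0^4$, by \eqref{3.conv}. Therefore,
\begin{equation}\label{3.PQ}
  |P(r_1)|\le Ce^{-L}r_1\lambda^{-2}N,\qquad
  \max_{[r_1,r_2]}|Q-Q(r_1)|\le Ce^{-L}N.
\end{equation}
For large $L$, this implies that $N\le2(|Q(r_1)|+\lambda r_1^{-2}|M(r_1)|)$. So the map
from the plane of tame solutions to $(M(r_1),Q(r_1))$ is injective, hence bijective.
This proves existence, uniqueness, and continuous dependence.

{\em Step 4: Conclusion.} For our data, $N\le6L\lambda r_1$. Since
$r_1^2/\lambda=r_1^{2/3}$, estimates \eqref{3.b}, \eqref{3.M}, and \eqref{3.PQ} give
$$
  r_1^{-2/3}|P(r_1)|+\max_{[r_1,r_2]}\Big|\frac{Q}{\lambda r_1}-\eta_2\Big|
  +\Big|\frac{R\gamma}{\lambda r_1}-c_1\eta_2\Big|\le CLe^{-L}.
$$
Together with \eqref{3.R} and $\theta/4>0.38$, this yields \eqref{3.out1}. In view of
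\eqref{3.conv}, it also yields the first statement in \eqref{3.out2} for $r\le r_2$.
For $r\ge r_2$, the interval $rI(r)$ contains $[-\frac12\lambda^{-2},\lambda^{-2}]$,
whereas $|r^{-1}e^{-w/n}Q|\le C_L\lambda^2/R\le\frac12\lambda^{-2}$ by \eqref{3.c}.
\end{proof}

\begin{theorem}\label{thm.prof}
There exist constants $\Lambda_0,L>0$ with the following property. If
$\Lambda_0\le\Lambda\le n/\Lambda_0$, then there are an exponent $\mu$ with
$$
  e^{-L\Lambda}\le n\mu\le e^{-3\Lambda/8}
$$
and a smooth, positive, radial solution $F$ to \eqref{3.F} such that $F(0)=1$ and,
for some $c_\infty>0$,
\begin{equation}\label{3.inf}
  F(r)=c_\infty r^\mu(1+O(1/r)),\qquad rF'(r)-\mu F(r)=O(r^{\mu-1})
  \quad\mbox{as }r\to\infty.
\end{equation}
\end{theorem}

\begin{proof}
Fix $L$ so large that Proposition \ref{prop.front} and Lemma \ref{lem.out} apply, and
let $\Lambda_0$ be large depending on $L$. Choose
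$\tau_-\in[\frac34\Lambda,\frac34\Lambda+\Theta]$ and $\tau_+=\tau_-+\Theta/2$ such that
$\pm e^{-i\sqrt3\tau_\pm/2}$ is a positive multiple of $z(0,1)$. For
$$
  (a,\tau_0)\in[a_-,a_+]\times[\tau_-,\tau_+],
$$
consider the regular solution with the parameters \eqref{3.par} up to the radius
$r_1=\lambda^{3/4}$, where $\lambda=\frac43(\tau_0+X(a))=\Lambda+O(1)$.
By Lemma \ref{lem.in}, its values at $r_1$ satisfy
\begin{equation}\label{3.match}
  w=L+o(1),\qquad y=\mathbf V_a(X(a))+o(1)\qquad\mbox{as }\Lambda_0\to\infty,
\end{equation}
uniformly on the rectangle. We continue it to $r\ge r_1$ by solving \eqref{3.lin}
together with the truncated equation
\begin{equation}\label{3.trunc}
  w'=\mbox{the point of $I(r)$ closest to }r^{-2}e^{-w/n}Q.
\end{equation}
This system is locally Lipschitz. Its solution is global, since $w$ is a priori locally
bounded and \eqref{3.lin} is linear, and it depends continuously on $(a,\tau_0)$.

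By \eqref{3.match} and Proposition \ref{prop.front}, Lemma \ref{lem.out} applies to this
function $w$, with $\eta_j$ equal to the value of $y_j$ at $r_1$. Let
$(\hat M,\hat Q,\hat P,\hat\gamma)$ be the resulting tame solution. We define the
continuous functions
$$
  \Phi_1(a,\tau_0)=r_1^{-2/3}\big(P(r_1)-\hat P(r_1)\big),\qquad
  \Phi_2(a,\tau_0)=\gamma-\hat\gamma.
$$
For $a=a_\pm$, Proposition \ref{prop.front}, \eqref{3.out1}, and \eqref{3.match} show
that $\pm\Phi_1\ge\frac12e^{-L/2}-o(1)>0$. For $\tau_0=\tau_\pm$, we have $p=0$ and
$$
  \pm\gamma=\frac{a}{|z(0,1)|g(\tau_\pm)}\ge c_Le^{-3\Lambda/8}
  >e^{-0.38\lambda}\ge|\hat\gamma|,
$$
so $\pm\Phi_2>0$. By the Poincar\'e--Miranda theorem, $\Phi_1$ and $\Phi_2$ have a
common zero in the rectangle.

At this zero, $(M,Q,P,\gamma)$ and $(\hat M,\hat Q,\hat P,\hat\gamma)$ solve the same
linear system with the same values at $r_1$, so they coincide for $r\ge r_1$. By
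\eqref{3.out2}, the truncation in \eqref{3.trunc} is inactive. Thus,
\eqref{3.lin}--\eqref{3.w} hold on $(0,\infty)$, and $F=e^{w/n}$ solves \eqref{3.F}.
Finally, \eqref{3.out2} gives $rw'=\gamma+O(1/r)$, which implies \eqref{3.inf}, and the
bounds for $n\mu=\gamma$ follow from \eqref{3.out1}.
\end{proof}

\begin{remark}[Role of the dimension]\rm
The construction uses that radial harmonic functions in $\R^3$ have a finite limit at
infinity. In two dimensions they grow logarithmically, and a formal computation
suggests that the outer level then sinks too fast to be matched by the ripples.
We do not know whether rupture occurs for $d=2$ and large $n$.
\qed
\end{remark}


\section{General periodic equation}\label{sec.torus}

We set $n_0=\Lambda_0^2$, fix $n\ge n_0$, and take the profile from
Theorem \ref{thm.prof} with $\Lambda=n/\Lambda_0$. Then $\mu\le e^{-c_0n}$ with
$c_0=3/(8\Lambda_0)$. We may assume that $n\mu\le1/8$, so that $3<\nu<4$. From now on,
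constants may depend on $n$. It is convenient to work on the time interval $[-T,0)$,
and we write
$$
  \ell(t)=(-\nu t)^{1/\nu},\qquad U(x,t)=\ell^\mu F(|x|/\ell),\qquad
  \varrho(x,t)=|x|+\ell(t).
$$
On the torus, $|x|$ is the distance to the origin, and $B_r=\{|x|<r\}$. We use the
classical $L^p$ and Schauder estimates for linear uniformly parabolic equations of
fourth order, in the interior and for the Cauchy problem \cite{Sol65}.

\begin{lemma}\label{lem.U}
The function $U$ extends smoothly to $(\R^3\times(-\infty,0])\setminus\{(0,0)\}$, with
$U(x,0)=c_\infty|x|^\mu$. It satisfies $U\ge c\varrho^\mu$ and
$|\pa_t^i\na^jU|\le C_{ij}\varrho^{\mu-j-\nu i}$ for all $i,j\ge0$.
\end{lemma}

\begin{proof}
By homogeneity, it suffices to prove smoothness and positivity up to $t=0$ near
$|x|=1$. There, \eqref{3.inf} shows that $U$, $1/U$, and $\na U$ are bounded and that
$|\pa_tU|\le C\ell^{1-\nu}=C|\ell'|$. So $U$ is H\"older continuous. We read
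$$
  \pa_tU+U^n\Delta^2U+nU^{n-1}\na U\cdot\na\Delta U=0
$$
as a linear equation with a H\"older continuous leading coefficient and a bounded
lower-order coefficient. Interior $L^p$ estimates, which are uniform up to the final
time, show that $\na U$ is H\"older continuous. Repeated use of the Schauder estimates
finishes the proof.
\end{proof}

For a point $(x_0,t_0)$ with $-T<t_0<0$ and $\varrho_0=\varrho(x_0,t_0)$, we consider
the cylinder
\begin{equation}\label{4.cyl}
  |x-x_0|<\varrho_0/8,\qquad \max\{-T,\,t_0-(\varrho_0/8)^\nu\}<t\le t_0,
\end{equation}
with the rescaled variables $(x-x_0)/\varrho_0$ and $(t-t_0)/\varrho_0^\nu$. The
\emph{enlarged} cylinder is defined with $\varrho_0/4$ in place of $\varrho_0/8$. On
both, $\varrho$ is comparable to $\varrho_0$. For $k\in\{0,3,4\}$ and $\kappa\in\R$,
let $\|\phi\|_{k,\kappa}$ be the supremum, over all cylinders \eqref{4.cyl}, of
$\varrho_0^{-\kappa}$ times the parabolic H\"older norm of order $k+\frac12$ of $\phi$
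in the rescaled variables. The latter norm comprises the maxima of $\pa_t^i\na^j\phi$
for $4i+j\le k$, their $\frac12$-H\"older seminorms in space for $4i+j=k$, and their
H\"older seminorms in time with exponent $(k+\frac12-4i-j)/4$ whenever this number
is less than one.

The linearization of the thin-film operator at $U$ is
$$
  \cL_0\phi=\diver(U^n\na\Delta\phi+nU^{n-1}\phi\na\Delta U).
$$
By Lemma \ref{lem.U}, the rescaled operators $\pa_t+\cL_0$ on the enlarged cylinders
are uniformly parabolic, with uniformly smooth coefficients. The next lemma inverts
$\pa_t+\cL_0$ at the price of choosing the initial datum.

\begin{lemma}\label{lem.R3}
There exist $\kappa\in(\mu,2\mu)$ and $C_*>0$ such that for every $T>0$ there is a
linear operator $G$, acting on functions on $\R^3\times[-T,0)$, with
$$
  (\pa_t+\cL_0)Gh=h,\qquad \|Gh\|_{4,\kappa}\le C_*\|h\|_{0,\kappa-\nu}.
$$
Moreover, $\phi=Gh$ has the property
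\begin{equation}\label{4.init}
  \phi(\cdot,-T)\in C_c^\infty(B_{C_*\ell(-T)}).
\end{equation}
\end{lemma}

\begin{proof}
By scaling, we may assume that $\ell(-T)=1$. Let $\phi(x,t)=\psi(\xi,s)$ with
$\xi=x/\ell$ and $s=-\log\ell$. The equation $(\pa_t+\cL_0)\phi=h$ becomes
\begin{equation}\label{4.psi}
  \pa_s\psi+\xi\cdot\na\psi+\cL_F\psi=\tilde h:=\ell^\nu h,
\end{equation}
where $\cL_F$ is $\cL_0$ with $F$ in place of $U$.

{\em Step 1: The semigroup.} Let $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$,
$\cH=L^2(\R^3;\langle\xi\rangle^{-4}d\xi)$, and
$[\psi]^2=\sum_{j=0}^2\|\langle\xi\rangle^{j-\nu/2}\na^j\psi\|_\cH^2$.
The coefficients of order $j$ in $\cL_F$ are $O(\langle\xi\rangle^{j-\nu})$, each
derivative gains a factor $\langle\xi\rangle^{-1}$, and
$F^n\ge c\langle\xi\rangle^{4-\nu}$. Integration by parts and interpolation of the
first derivatives show that the form of $\cL_F$ is bounded with respect to $[\,\cdot\,]$
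and that
$$
  (\cL_F\psi,\psi)_\cH\ge c[\psi]^2-C\|\langle\xi\rangle^{-\nu/2}\psi\|_\cH^2.
$$
In the variables $(x,t)$ there is no transport term, and Lions' theorem
\cite[Chapter 3]{LiMa72} provides, on compact time intervals, a unique solution that is
continuous in $\cH$ and has square-integrable $[\,\cdot\,]$. Hence, \eqref{4.psi} is
solved by a strongly continuous semigroup $S(s)$ on $\cH$ and Duhamel's formula. Since
$\diver(\xi\langle\xi\rangle^{-4})=(-1+4\langle\xi\rangle^{-2})\langle\xi\rangle^{-4}$,
the solutions with $\tilde h=0$ satisfy
\begin{equation}\label{4.en}
  \frac{d}{ds}\|\psi\|_\cH^2+\|\psi\|_\cH^2+c[\psi]^2
  \le C\|\langle\xi\rangle^{-1}\psi\|_\cH^2.
\end{equation}

Let $\psi_j\rightharpoonup0$ in $\cH$ with $\|\psi_j\|_\cH\le1$. By \eqref{4.en} and the
Aubin--Lions lemma, $S(\cdot)\psi_j$ is bounded in $L^\infty(0,1;\cH)$ and tends to zero
in $L^2(0,1;L^2_{\rm loc})$. So the integral over $(0,1)$ of the right-hand side of
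\eqref{4.en} tends to zero, and $\limsup_j\|S(1)\psi_j\|_\cH\le e^{-1/2}$. This means
that the distance from $S(1)$ to the compact operators is at most $e^{-1/2}$.
Consequently, the spectrum of $S(1)$ outside the closed disk of radius $e^{-1/2}$
consists of isolated eigenvalues of finite multiplicity.

{\em Step 2: The initial datum.} As $2\mu<1/2$, we can choose $\kappa\in(\mu,2\mu)$
such that the circle of radius $e^{-\kappa}$ does not meet the spectrum. Let $\Pi$ be
the spectral projection for the exterior of this circle. It is real, has finite rank,
and commutes with $S(s)$. The semigroup extends to a group on $\Pi\cH$ and, for some
$\eps>0$,
$$
  \|S(s)(1-\Pi)\|\le Ce^{-(\kappa+\eps)s},\qquad
  \|S(-s)\Pi\|\le Ce^{(\kappa-\eps)s}\qquad\mbox{for }s\ge0.
$$
By density, there is a linear map $E:\Pi\cH\to C_c^\infty(\R^3)$ with $\Pi E=1$.
Let $\|h\|_{0,\kappa-\nu}\le1$, so that $\|\tilde h(s)\|_\cH\le Ce^{-\kappa s}$.
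We define $\phi=Gh$ by solving \eqref{4.psi} with
$$
  \psi(0)=-E\int_0^\infty S(-s)\Pi\tilde h(s)ds.
$$
This datum lies in a bounded subset of a fixed finite-dimensional space of test
functions, which gives \eqref{4.init}. We have
$\Pi\psi(s)=-\int_s^\infty S(s-s')\Pi\tilde h(s')ds'$. Using Duhamel's formula for
$(1-\Pi)\psi$, we arrive at $\|\psi(s)\|_\cH\le Ce^{-\kappa s}=C\ell^\kappa$.

{\em Step 3: H\"older estimates.} On an enlarged cylinder, $|x|\le2\varrho_0$ and
$\ell\le2\varrho_0$. Since $|dt|=\ell^{\nu-1}|d\ell|$, the integral of $\phi^2$ over it
is at most
$$
  C\int_0^{2\varrho_0}\ell^3\Big(\frac{\varrho_0}{\ell}\Big)^4
  \ell^{2\kappa}\ell^{\nu-1}d\ell\le C\varrho_0^{3+\nu+2\kappa}.
$$
So $\varrho_0^{-\kappa}\phi$ is bounded in $L^2$ in the rescaled variables. We subtract
from it the solution to a Cauchy problem whose coefficients, right-hand side, and (if
the cylinder reaches $t=-T$) initial datum agree with the given ones near the smaller
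cylinder and are cut off outside. That solution obeys the global Schauder estimate. The
difference solves the homogeneous equation locally and, if the cylinder reaches $t=-T$,
it can be extended by zero to earlier times. Interior estimates bound its derivatives
by its $L^2$ norm, with constants that do not depend on the length of the time
interval. Hence $\|\phi\|_{4,\kappa}\le C$.
\end{proof}

We pass to the torus and write \eqref{1.eq} as $\pa_tu+\cA(u)=0$. Let
$\chi_r(x)=\chi(x/r)$, where $\chi\in C_c^\infty(B_2)$, $0\le\chi\le1$, and $\chi=1$
on $B_1$. Given $\bar u\in(0,1)$, we fix $r\in(0,\frac18)$ so small that $U<\bar u$ on
$B_{2r}$ for small $|t|$, and we define
$$
  \bar U=\chi_rU+(1-\chi_r)\bar u,\qquad \cL=\cA'(\bar U).
$$
On a cylinder \eqref{4.cyl}, put $u=\varrho_0^\mu v$. In the rescaled variables,
\begin{equation}\label{4.A}
  \varrho_0^{\nu-\mu}\cA(u)=\diver\Big(v^nm_0(\varrho_0^\mu v)
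  \na\big(\Delta v-\varrho_0^{2-\mu}f(\varrho_0^\mu v)\big)\Big).
\end{equation}
Let $v$ be close to $\varrho_0^{-\mu}\bar U$. By \eqref{1.ass} and $2-\mu-n\mu\ge\mu$,
the coefficients of \eqref{4.A} and all their derivatives with respect to $v$ differ
from those of $\diver(v^n\na\Delta v)$ by $O(\varrho_0^\mu)$.

We also need that lower-order norms are small on short time intervals. Let $\phi$
satisfy \eqref{4.init}, let $\delta>0$, and let $T$ be small depending on $\delta$.
Every cylinder with $\varrho_0\ge\delta$ then starts at $t=-T$, where $\phi$ vanishes.
The H\"older continuity in time shows that
\begin{equation}\label{4.short}
  \mbox{the cylinders with $\varrho_0\ge\delta$ contribute at most
  $C_\delta T^{1/8}\|\phi\|_{4,\kappa}$ to }\|\phi\|_{3,\kappa}.
\end{equation}
On the other cylinders, $\varrho_0^{\kappa-\mu}\le\delta^{\kappa-\mu}$. As $\delta$ is
arbitrary, functions on the torus with the property \eqref{4.init} satisfy
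\begin{equation}\label{4.small}
  \|\phi\|_{3,\mu}\le\eps_T\|\phi\|_{4,\kappa},\qquad
  \mbox{where }\eps_T\to0\mbox{ as }T\to0.
\end{equation}

\begin{lemma}\label{lem.T3}
For small $T>0$, there is a linear operator $G_T$, acting on functions on
$\T^3\times[-T,0)$, such that $(\pa_t+\cL)G_Th=h$, the function $G_Th$ satisfies
\eqref{4.init}, and $\|G_Th\|_{4,\kappa}\le C\|h\|_{0,\kappa-\nu}$ with $C$ independent
of $T$.
\end{lemma}

\begin{proof}
Let $0<\delta<r/4$ and let $\ell(-T)$ be small compared with $\delta$. Multiplication
by $\chi_\delta$ is then bounded in our norms, uniformly in $\delta$. Set
$\phi_1=G(\chi_\delta h)$ and let $\phi_2$ solve the uniformly parabolic problem
$$
  \big(\pa_t+(1-\chi_{\delta/4})\cL+\chi_{\delta/4}\Delta^2\big)\phi_2
  =(1-\chi_\delta)h\quad\mbox{in }\T^3,\qquad \phi_2(\cdot,-T)=0,
$$
whose coefficients are smooth up to $t=0$. The function
$\tilde Gh=\chi_{2\delta}\phi_1+(1-\chi_{\delta/2})\phi_2$ satisfies \eqref{4.init},
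$\|\tilde Gh\|_{4,\kappa}\le C_\delta\|h\|_{0,\kappa-\nu}$, and
$$
  \mathcal Eh:=(\pa_t+\cL)\tilde Gh-h
  =\chi_{2\delta}(\cL-\cL_0)\phi_1+[\cL,\chi_{2\delta}]\phi_1
  -[\cL,\chi_{\delta/2}]\phi_2.
$$
By \eqref{4.A}, the first term has norm at most $C\delta^\mu\|h\|_{0,\kappa-\nu}$. The
commutators have order three and are supported in $\{\delta/2\le|x|\le4\delta\}$. By the
argument for \eqref{4.short}, they contribute at most
$C_\delta T^{1/8}\|h\|_{0,\kappa-\nu}$. Choosing first $\delta$ and then $T$ small, we
achieve that $\|\mathcal E\|\le1/2$, and we set $G_T=\tilde G(1+\mathcal E)^{-1}$.
\end{proof}

We can now prove the main result, which is stated in the original time variable.

\begin{theorem}\label{thm.main}
There exist $n_0,c_0>0$ such that for every $n\ge n_0$ the following holds with some
$\mu\in(0,e^{-c_0n}]$, $\nu=4-n\mu$, and $c_\infty>0$. Let $m$ and $f$ satisfy
\eqref{1.ass}, let $\bar u\in(0,1)$, and let $\eps>0$. Then there exist $T\in(0,\eps)$
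and $u\in C(\T^3\times[0,T])$ with the following properties.

{\rm (i)} Away from the point $(0,T)$, the function $u$ is smooth, takes values in
$(0,1)$, and solves \eqref{1.eq}.

{\rm (ii)} The smooth positive datum $u^0=u(\cdot,0)$ equals $\bar u$ outside $B_\eps$,
and
$$
  \|u^0-\bar u\|_{H^1(\T^3)}+\|(u^0)^{-n}-\bar u^{-n}\|_{L^1(\T^3)}\le\eps.
$$

{\rm (iii)} It holds that $u(0,T)=0$. More precisely,
$$
  \lim_{t\to T}\frac{u(0,t)}{(\nu(T-t))^{\mu/\nu}}=1,\qquad
  \lim_{x\to0}\frac{u(x,T)}{|x|^\mu}=c_\infty.
$$

In particular, for every $d\ge3$, equation \eqref{1.eq} on $\T^d$ has a smooth,
strictly positive solution that reaches zero in finite time.
\end{theorem}

\begin{proof}
We work on $[-T,0)$ and look for $u=\bar U+G_Th$. Equation \eqref{1.eq} is equivalent to
\begin{equation}\label{4.fix}
  h=-h_0-\cN(G_Th),
\end{equation}
where
$$
  h_0=\pa_t\bar U+\cA(\bar U),\qquad \cN(\phi)=\cA(\bar U+\phi)-\cA(\bar U)-\cL\phi.
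$$
Since $U$ solves \eqref{1.tfe} and $\kappa<2\mu$, formula \eqref{4.A} and
Lemma \ref{lem.U} show that $\|h_0\|_{0,\kappa-\nu}\le C_0$ with $C_0$ independent of
small $T$. The operator \eqref{4.A} is affine in the fourth derivatives, with a
coefficient that depends only on $v$. Every term of its second derivative therefore
contains a factor of order at most three. Hence, if $\|\phi_1\|_{3,\mu}$ and
$\|\phi_2\|_{3,\mu}$ are small,
\begin{align*}
  \|\cN(\phi_1)-\cN(\phi_2)\|_{0,\kappa-\nu}
  &\le C\max_j\|\phi_j\|_{3,\mu}\,\|\phi_1-\phi_2\|_{4,\kappa} \\
  &\phantom{xx}{}+C\max_j\|\phi_j\|_{4,\kappa}\,\|\phi_1-\phi_2\|_{3,\mu}.
\end{align*}
By \eqref{4.small} and Lemma \ref{lem.T3}, the map $h\mapsto\cN(G_Th)$ has Lipschitz
constant $C\eps_T$ on the ball $\|h\|_{0,\kappa-\nu}\le2C_0$, and it vanishes at $h=0$.
Thus, \eqref{4.fix} has a solution in this ball if $T$ is small.

The function $\phi=G_Th$ satisfies $|\phi|\le C\varrho^\kappa$ and
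$|\phi|\le C\eps_T\varrho^\mu$. For small $T$, it follows that
$\bar U/2\le u\le(1+\bar u)/2$. The initial datum is smooth by \eqref{4.init}, so
Schauder estimates show that $u$ is smooth on $\T^3\times[-T,0]$ away from $(0,0)$.
Near that point,
$$
  u=U\big(1+O(\varrho^{\kappa-\mu})\big).
$$
After a shift of time, this proves continuity, (i), and (iii).

For small $T$, the datum $u^0$ equals $\bar u$ outside $B_{2r}$. On $B_{2r}$, we have
$u^0\ge c|x|^\mu$ and $|\na\bar U|\le C|x|^{\mu-1}+C/r$, with constants independent of
$r$. Moreover, $\phi(\cdot,-T)\to0$ in $H^1$ as $T\to0$, by \eqref{4.init} and
$|\na\phi|\le C\varrho^{\kappa-1}$. The sum of the norms in (ii) is therefore at most
$Cr^{1/2}+o(1)$ as $T\to0$, and (ii) follows by choosing first $r$ and then $T$ small.

For $d>3$, we regard $u$ as a function that is independent of the last $d-3$ variables.
\end{proof}

\begin{remark}[Numerical schemes]\rm
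Let $u$ be the solution from Theorem \ref{thm.main}, and let positive discrete solutions
converge to $u$ in $L^1(\T^3\times(0,T))$ as the grid is refined. By (iii), their infima
tend to zero. Thus, for $d\ge3$ and $n\ge n_0$, no convergent scheme for \eqref{1.tfe}
has a grid-independent positive lower bound for all smooth positive data, whichever
entropies it dissipates.
\qed
\end{remark}


\begin{thebibliography}{99}

\bibitem{AEG15} P.~\'Alvarez-Caudevilla, J.~D.~Evans, and V.~A.~Galaktionov. Towards
optimal regularity for the fourth-order thin film equation in $\R^N$: Graveleau-type
focusing self-similarity. arXiv:1505.01267, 2015.

\bibitem{ArGr93} D.~G.~Aronson and J.~Graveleau. A self-similar solution to the focusing
problem for the porous medium equation. {\em Europ. J. Appl. Math.} 4 (1993), 65--81.

\bibitem{BBD95} E.~Beretta, M.~Bertsch, and R.~Dal Passo. Nonnegative solutions of a
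fourth-order nonlinear degenerate parabolic equation.
{\em Arch. Ration. Mech. Anal.} 129 (1995), 175--200.

\bibitem{BeFr90} F.~Bernis and A.~Friedman. Higher order nonlinear degenerate parabolic
equations. {\em J. Diff. Eqs.} 83 (1990), 179--206.

\bibitem{BBDK94} A.~Bertozzi, M.~Brenner, T.~Dupont, and L.~Kadanoff. Singularities and
similarities in interface flows. In: L.~Sirovich (ed.). {\em Trends and Perspectives in
Applied Mathematics}. Springer, New York, 1994, 155--208.

\bibitem{BePu96} A.~Bertozzi and M.~Pugh. The lubrication approximation for thin viscous
films: regularity and long-time behavior of weak solutions.
{\em Commun. Pure Appl. Math.} 49 (1996), 85--123.

\bibitem{BDGG98} M.~Bertsch, R.~Dal Passo, H.~Garcke, and G.~Gr\"un. The thin viscous
flow equation in higher space dimensions. {\em Adv. Diff. Eqs.} 3 (1998), 417--440.

\bibitem{BrJu20} M.~Braukhoff and A.~J\"ungel. Entropy-dissipating finite-difference
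schemes for nonlinear fourth-order parabolic equations. arXiv:2001.03742, 2020.

\bibitem{CoLe55} E.~Coddington and N.~Levinson. {\em Theory of Ordinary Differential
Equations}. McGraw-Hill, New York, 1955.

\bibitem{DGG98} R.~Dal Passo, H.~Garcke, and G.~Gr\"un. On a fourth-order degenerate
parabolic equation: global entropy estimates, existence, and qualitative behavior of
solutions. {\em SIAM J. Math. Anal.} 29 (1998), 321--342.

\bibitem{DDFBM26} R.~Dharma, M.~Dallaston, M.~Fontelos, B.~Bradshaw-Hajek, and S.~McCue.
Self-similar rupture of a thin viscous filament in a Hele-Shaw cell.
arXiv:2611.25298, 2026.

\bibitem{ElGa96} C.~Elliott and H.~Garcke. On the Cahn--Hilliard equation with
degenerate mobility. {\em SIAM J. Math. Anal.} 27 (1996), 404--423.

\bibitem{GGU26} L.~Giacomelli, G.~Gr\"un, and J.~Utley. Integral inequalities for the
thin-film equation in multiple space dimension: improvements and applications.
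Preprint, cvgmt.sns.it, paper 7847.

\bibitem{GrRu00} G.~Gr\"un and M.~Rumpf. Nonnegativity preserving convergent schemes for
the thin film equation. {\em Numer. Math.} 87 (2000), 113--152.

\bibitem{HiJa26} B.~Hilder and J.~Jansen. Finite-time rupture for the thin-film equation
for $0<n<1$. arXiv:2612.11577, 2026.

\bibitem{LiMa72} J.-L.~Lions and E.~Magenes. {\em Non-Homogeneous Boundary Value
Problems and Applications}, Vol.~I. Springer, Berlin, 1972.

\bibitem{MRRS22} F.~Merle, P.~Rapha\"el, I.~Rodnianski, and J.~Szeftel. On blow up for
the energy super critical defocusing nonlinear Schr\"odinger equations.
{\em Invent. Math.} 227 (2022), 247--413.

\bibitem{Sol65} V.~A.~Solonnikov. On boundary value problems for linear parabolic
systems of differential equations of general form.
{\em Trudy Mat. Inst. Steklov} 83 (1965), 3--163.

\bibitem{TuSc90} E.~Tuck and L.~Schwartz. A numerical and asymptotic study of some
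third-order ordinary differential equations relevant to draining and coating flows.
{\em SIAM Review} 32 (1990), 453--469.

\bibitem{ZFSDTKS18} Z.~Zheng, M.~Fontelos, S.~Shin, M.~Dallaston, D.~Tseluiko,
S.~Kalliadasis, and H.~Stone. Healing capillary films.
{\em J. Fluid Mech.} 838 (2018), 404--434.

\bibitem{ZhBe00} L.~Zhornitskaya and A.~Bertozzi. Positivity-preserving numerical
schemes for lubrication-type equations. {\em SIAM J. Numer. Anal.} 37 (2000), 523--555.

\end{thebibliography}
\end{document}
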